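\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\tr}{tr}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ol}{\overline}
\newcommand{\hE}{\widehat{E}}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[Log canonical orbit closures]{Log canonicity of orbit closures \\ characterizes tame algebras}
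\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a finite dimensional algebra over an algebraically closed field of characteristic zero. We prove that $A$ is tame if and only if, in each dimension, the normalized orbit closures of almost all indecomposable modules are log canonical with respect to a divisor supported outside the orbit. In particular, these varieties have Du Bois singularities. Over a tame algebra the Du Bois property also holds for all $\tau$-rigid modules. An example shows that rational singularities cannot be expected.
\end{abstract}

\maketitle

\section*{Introduction and the main results}

We work over an algebraically closed field $k$ of characteristic $0$. An algebra is a finite dimensional $k$-algebra given by a quiver, possibly with oriented cycles, and an admissible ideal. By~\cite{Bon} this is no restriction for the questions considered here. Modules are finite dimensional, $[Y, Z] := \dim_k \Hom_A (Y, Z)$, and $\tau$, $\tau^-$ are the Auslander--Reiten translations. We count the representation-finite algebras among the tame ones.

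The modules of dimension vector $\bd$ over an algebra $A$ form an affine variety $\rep_A (\bd)$, and their isomorphism classes are the orbits of a product $\GL (\bd)$ of general linear groups. We write $\calO (M)$ for the orbit of a module $M$, and $X (M)$ for the normalization of its closure $\ol{\calO (M)}$.

Orbit closures are normal and have rational singularities for nilpotent matrices~\cite{KP} and for quivers of types $\bbA$ and $\mathbb{D}$~\cite{ADK, BZ1}. Already for the Kronecker quiver they may be neither normal nor Cohen--Macaulay~\cite{Zw2}. Nevertheless, there are positive results for special modules over tame algebras. Bobi\'nski and Zwara~\cite{BZ2} proved normality for directing modules. Bobi\'nski~\cite{Bob} proved that the closure of a maximal orbit of a $\tau$-periodic module over a tame concealed-canonical algebra is a complete intersection. He also showed that it is normal, apart from certain one-parameter families in type $(2,2,2,2)$.

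These results rely on detailed knowledge of the module categories involved. They raise two questions. Which property of the singularities follows from tameness alone? Does this property distinguish the tame algebras from the wild ones? Tame quivers can be recognized from their semi-invariants~\cite{SW}, but for general algebras good geometry of the moduli spaces does not force tameness~\cite{CC}.

We answer both questions. By a \emph{boundary divisor} on $X (M)$ we mean an effective $\bbQ$-divisor, possibly zero, whose support does not meet $\calO (M)$. Log canonical pairs are recalled in Section~\ref{section preliminaries}. ``Almost all'' means all but finitely many up to isomorphism.

\begin{maintheorem} \label{theorem main}
The following conditions are equivalent for an algebra $A$.
\begin{enumerate}
\item $A$ is tame.
\item For each $n$ and almost all indecomposable modules $M$ of dimension $n$, there is a boundary divisor $\Delta$ such that the pair $(X (M), \Delta)$ is log canonical.
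\item Condition \textup{(2)} holds with $\Delta$ reduced and $K_{X (M)} + \Delta \sim 0$.
\end{enumerate}
\end{maintheorem}

Crawley-Boevey~\cite{CB} showed that, over a tame algebra, $\tau M \simeq M$ for almost all indecomposable modules $M$ of each dimension. (The converse was recently obtained in~\cite{CCWX}; we do not use it.) Hence the implication from (1) to (3) is a consequence of the next theorem, which also covers decomposable modules.

\begin{maintheorem} \label{theorem tame}
Let $M$ be a module over a tame algebra. Assume that $\tau M \simeq M' \oplus M''$, where $M'$ is a direct summand of $M$ and $[M, M''] = 0$, or that $\tau^- M \simeq M' \oplus M''$, where $M'$ is a direct summand of $M$ and $[M'', M] = 0$. Then there is an effective divisor $\Delta$ on $X (M)$ such that $K_{X (M)} + \Delta \sim 0$ and $(X (M), \Delta)$ is log canonical. If $\tau M \simeq M$, then $\Delta$ can be chosen to be a reduced boundary divisor.
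\end{maintheorem}

An irreducible component $C$ of $\rep_A (\bd)$ is called generically $\tau$-reduced if the orbit of a general $M \in C$ has codimension $[M, \tau M]$ in $C$. Since log canonical singularities are Du Bois~\cite{KK}, we obtain the following.

\begin{maincorollary} \label{corollary DB}
Let $A$ be a tame algebra. Then $X (M)$ has Du Bois singularities for almost all indecomposable modules $M$ of each dimension, for each $M$ with $[M, \tau M] = 0$, and for a general $M$ in each generically $\tau$-reduced component.
\end{maincorollary}

For a selfinjective algebra, the free modules suffice to detect all three representation types.

\begin{maincorollary} \label{corollary selfinjective}
A selfinjective algebra $A$ is representation-finite \textup{(}respectively, tame\textup{)} if and only if for each $m$ there is a boundary divisor $\Delta$ such that $(X (A^m), \Delta)$ is Kawamata log terminal \textup{(}respectively, log canonical\textup{)}.
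\end{maincorollary}

By~\cite{Bob}, the orbit closures in Theorem~\ref{theorem tame} need not be normal. In Section~\ref{section example} we show that ``Du Bois'' cannot be improved to ``rational'' in Corollary~\ref{corollary DB}: some of the normal complete intersections found in~\cite{Bob} have non-rational singularities. We do not know whether $X (M)$ is Du Bois for every module $M$ over a tame algebra.

Here is the idea of the proofs. A formal arc in $\ol{\calO (M)}$ gives a lattice $\Lambda$ containing $M [[t]]$, and hence a finite dimensional module $Z = \Lambda / M [[t]]$. The lattices with a given $Z$ form a set of dimension at most $[Z, M] - r$, where $r$ is the number of indecomposable summands of $Z$. Over a tame algebra, $Z$ itself depends on at most $r$ parameters. The resulting bound $[Z, M]$ says exactly that a natural twisted volume form on $\calO (M)$ has at most simple poles. Over a wild algebra, two-parameter families of modules $Z$ force poles of higher order.

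Several ingredients have a history. The passage between degenerations and the modules $Z$ is due to Riedtmann~\cite{Rie} and Zwara~\cite{Zw1}, and counting parameters over tame algebras goes back to de la Pe\~na~\cite{dlP}. Hinich~\cite{Hin} and Panyushev~\cite{Pan} used invariant volume forms to study normalized closures of nilpotent orbits. Lemma~\ref{lemma tangent} is an equivariant version of the computation of discrepancies by arcs~\cite{ELM}; formal curves in homogeneous spaces appear in~\cite{LV}. A different link between log canonicity and tameness is known for Cohen--Macaulay modules over surface singularities~\cite{DGK}.

Section~\ref{section preliminaries} collects the facts we quote. We count lattices in Section~\ref{section lattices} and relate them to arcs in Section~\ref{section arcs}. Section~\ref{section canonical} computes the canonical class of a resolution of an arbitrary orbit closure, and Section~\ref{section obstruction} gives an obstruction to log canonicity. After the example in Section~\ref{section example}, the main results are proved in Section~\ref{section proofs}.

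\section{Preliminaries} \label{section preliminaries}

Let $A$ be an algebra with quiver $Q$, and let $\bd$ be a dimension vector. We put $G := \GL (\bd) = \prod_{x \in Q_0} \GL (\bd (x))$ and denote by $\frg$ its Lie algebra, that is, the space of the graded endomorphisms of $k^{\bd} := \bigoplus_x k^{\bd (x)}$. For $\theta \in \bbZ^{Q_0}$ and a module $Z$ we write
\[
\chi_\theta (g) := \prod_x (\det g_x)^{\theta (x)} \qquad \text{and} \qquad \theta (Z) := \sum_x \theta (x) \dim_k Z (x).
\]
Every character of $G$ is of the form $\chi_\theta$.

The algebra $A$ is tame if for each $n$ there are finitely many $A$-$k [y]$-bimodules $B$, free of finite rank over $k [y]$, such that every indecomposable module of dimension $n$ is isomorphic to a fibre $B / B (y - c)$, $c \in k$, of one of them. We quote two theorems.

\begin{proposition} \label{proposition quoted}
Let $A$ be an algebra.
\begin{enumerate}
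\item \textup{\cite[Theorem~D]{CB}} If $A$ is tame, then $\tau M \simeq M$ for almost all indecomposable modules $M$ of each dimension.
\item \textup{\cite{Dro, CB}} If $A$ is not tame and $\Gamma := k [x_1, x_2, x_3]$, then there is an $A$-$\Gamma$-bimodule $B$, free of finite rank over $\Gamma$, such that $B \otimes_\Gamma -$ sends indecomposable modules to indecomposable ones and non-isomorphic modules to non-isomorphic ones.
\end{enumerate}
\end{proposition}

Part (2) is usually stated for $k \langle x, y \rangle$. One passes to $\Gamma$ by composing with the standard full exact embedding of the $\Gamma$-modules into the $k \langle x, y \rangle$-modules; see~\cite[Chapter~XIX]{SS}.

Let $0 \to M \to I^0 \to I^1$ be a minimal injective copresentation, and let $D := \Hom_k (-, k)$. The definition of $\tau^-$ gives an exact sequence, functorial in $Z$,
\begin{multline} \label{equation AR}
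0 \to \Hom_A (Z, M) \to \Hom_A (Z, I^0) \\
\to \Hom_A (Z, I^1) \to D \Hom_A (\tau^- M, Z) \to 0.
\end{multline}
Let $\theta_M (x)$ be the multiplicity in $I^0$ of the indecomposable injective module at $x$, minus its multiplicity in $I^1$. Then
\begin{equation} \label{equation hom}
[Z, M] = \theta_M (Z) + [\tau^- M, Z].
\end{equation}

Now let $X$ be a normal variety and $\Delta$ an effective $\bbQ$-divisor such that $K_X + \Delta$ is $\bbQ$-Cartier. Let $\pi : W \to X$ be a resolution such that the exceptional locus and the strict transform of $\Delta$ lie in a simple normal crossing divisor. Write $K_W + B = \pi^* (K_X + \Delta)$ with $\pi_* B = \Delta$. The pair $(X, \Delta)$ is \emph{log canonical} if all coefficients of $B$ are at most $1$, and \emph{Kawamata log terminal} if they are smaller than $1$. This does not depend on $\pi$~\cite[Section~2.3]{KM}. If $(X, \Delta)$ is log canonical, then $X$ is Du Bois~\cite[Theorem~1.4]{KK}.

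\section{Lattices} \label{section lattices}

Fix an algebra $A$ and $M \in \rep_A (\bd)$. Put $R := k [[t]]$, $K := k ((t))$, $M_R := M \otimes_k R$ and $M_K := M \otimes_k K$.

By a \emph{lattice} we mean an $A \otimes_k R$-submodule $\Lambda$ of $M_K$ such that $M_R \subseteq \Lambda \subseteq t^{-n} M_R$ for some $n$. We denote by $Z (\Lambda)$ the $A$-module $\Lambda / M_R$. The lattices with $\dim_k Z (\Lambda) = n$ form a closed subset of a Grassmannian of subspaces of $t^{-n} M_R / M_R$, and dimensions of sets of lattices refer to this structure. Since $M_R$ is a direct summand of the $A$-module $M_K$,
\begin{equation} \label{equation split}
\Lambda \simeq M_R \oplus Z (\Lambda) \qquad \text{as $A$-modules}.
\end{equation}

Let $Z$ be a module. A pair $(\nu, u) \in \End_A (Z) \times \Hom_A (Z, M)$ is called \emph{admissible} if $\nu$ is nilpotent and $\ker \nu \cap \ker u = 0$.

\begin{lemma} \label{lemma pairs}
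The group $\Aut (Z)$ acts freely on the set of the admissible pairs, and the orbits correspond bijectively to the lattices $\Lambda$ with $Z (\Lambda) \simeq Z$.
\end{lemma}

\begin{proof}
Let $\nu$ be nilpotent. The $A$-homomorphisms $j : Z \to M_K / M_R$ with $j \nu = t j$ are precisely the maps
\[
j (z) = \sum_{i \geq 0} u (\nu^i z) \, t^{-i-1}, \qquad u \in \Hom_A (Z, M).
\]
The kernel of $j$ is stable under $\nu$, and its intersection with $\ker \nu$ is $\ker \nu \cap \ker u$. Thus the admissible pairs correspond to the $A$-monomorphisms $Z \to M_K / M_R$ whose image is stable under $t$.
\end{proof}

We need a second description of this correspondence. For $\nu \in \End_A (Z)$, $u \in \Hom_A (Z, M)$ and $c \in k$, put
\begin{equation} \label{equation coker}
N (\nu, u, c) := \Coker \bigl( (c - \nu, -u) : Z \to Z \oplus M \bigr),
\end{equation}
and let $\varphi (\nu, u, c) : M \to N (\nu, u, c)$ be the natural map. If $(c - \nu, -u)$ is injective, then this cokernel has dimension vector $\bd$, and $\varphi (\nu, u, c)$ is invertible exactly when $c - \nu$ is.

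Suppose that $(\nu, u)$ is admissible. The map $Z_R \oplus M_R \to M_K$ given by $(z, m) \mapsto u (t - \nu)^{-1} z + m$ identifies the $A \otimes_k R$-module $N (\nu, u, t)$ with the lattice of $(\nu, u)$. Under this identification $\varphi (\nu, u, t)$ is the inclusion of $M_R$.

The next lemma is the only place where the definition of tameness enters the geometry.

\begin{lemma} \label{lemma tame}
Let $\mathcal{L}$ be a constructible set of lattices such that $\dim_k Z (\Lambda) = n > 0$ and $[Z (\Lambda), M] = h$ for all $\Lambda \in \mathcal{L}$. If $A$ is tame, then $\dim \mathcal{L} \leq h$. If $A$ is representation-finite, then $\dim \mathcal{L} \leq h - 1$.
\end{lemma}

\begin{proof}
The quotient of $\End_A (Z)$ by its radical is a product of matrix algebras. Hence the nilpotent elements have codimension in $\End_A (Z)$ equal to the number of indecomposable summands of $Z$.

Let $A$ be tame. Every module of dimension $n$ occurs in one of finitely many families $(Z_y)_{y \in \bbA^r}$, with varying $r$, where $Z_y$ is a direct sum of fibres of $r$ non-zero bimodules. In particular, $Z_y$ has at least $r$ indecomposable summands. Fix such a family and a number $e$. Consider the triples $(y, \nu, u)$ such that $[Z_y, Z_y] = e$, $[Z_y, M] = h$, and $(\nu, u)$ is admissible for $Z_y$. They form a variety of dimension at most
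\[
r + (e - r) + h = e + h.
\]
By Lemma~\ref{lemma pairs}, the fibres of the map from this variety to the lattices are unions of free orbits of groups of dimension $e$. So its image has dimension at most $h$. Finitely many such images cover $\mathcal{L}$.

If $A$ is representation-finite, there are only finitely many $Z$, and each contributes a set of dimension at most $(e - 1) + h - e$.
\end{proof}

By a \emph{$p$-parameter family} we mean a morphism $y \mapsto Z_y$ from a smooth irreducible variety $S$ of dimension $p$ to some $\rep_A (\bz)$, such that all $Z_y$ are indecomposable and each isomorphism class occurs for only finitely many $y$.

\begin{lemma} \label{lemma family}
Let $(Z_y)_{y \in S}$ be a $p$-parameter family, $p \geq 0$. Assume that $e := [Z_y, Z_y]$ and $h := [Z_y, M]$ do not depend on $y$, and that some $Z_y$ has an admissible pair. Then the triples $(y, \nu, u)$ with $(\nu, u)$ admissible for $Z_y$ form a smooth irreducible variety $T$. The lattices coming from any non-empty open subset of $T$ form a set of dimension $p + h - 1$.
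\end{lemma}

\begin{proof}
An endomorphism of $Z_y$ is nilpotent if and only if its trace is zero. Therefore $T$ is a non-empty open subset of a vector bundle of rank $(e - 1) + h$ over $S$. By Lemma~\ref{lemma pairs}, each non-empty fibre of the map to the lattices is a finite union of orbits of dimension $e$.
\end{proof}

\section{Arcs} \label{section arcs}

We keep $A$ and $M$ fixed and put $X := X (M)$. We regard $\calO (M)$ as an open subset of $X$.

For a module $Y$, the spaces $\Hom_A (Y, N)$, $N \in \calO (M)$, form a subbundle of the trivial bundle whose fibre is the space of the graded linear maps $Y \to k^{\bd}$. They therefore define an equivariant morphism from $\calO (M)$ to a Grassmannian. Take these morphisms for the indecomposable summands $Y$ of $M \oplus \tau^- M$, form the closure of their joint graph over $X$, and apply functorial resolution of singularities~\cite[Chapter~3]{Kol}. We obtain a smooth $G$-variety $W$ and a projective equivariant morphism $\pi : W \to X$ with the following properties.
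\begin{itemize}
\item The morphism $\pi$ is an isomorphism over $\calO (M)$, and $E := W \setminus \calO (M)$ is a simple normal crossing divisor. Its components $E_i$ are $G$-stable.
\item For each $Y \in \add (M \oplus \tau^- M)$, the above bundle extends to a subbundle $V_Y$ of the trivial bundle over $W$.
\end{itemize}

Let $P \subseteq W \times \frg$ be the total space of $V_M$, with projections $q : P \to W$ and $\varphi : P \to \frg$. The group $G$ acts on $P$ by $g (w, \varphi) := (g w, g \varphi)$, and the natural morphism $P \to \rep_A (\bd) \times \frg$ is proper. By means of $g \mapsto (g M, g)$ we identify $G$ with the open subset of $P$ where $\varphi$ is invertible. Put $\hE := q^{-1} (E)$ and $\hE_i := q^{-1} (E_i)$. We have an equivariant isomorphism
\begin{equation} \label{equation omegaP}
\omega_P (\hE) \simeq q^* \bigl( \omega_W (E) \otimes (\det V_M)^{-1} \bigr).
\end{equation}

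For $Y$ as above, composition with $\varphi$ maps the trivial bundle with fibre $\Hom_A (Y, M)$ to $q^* V_Y$. Let $b_Y$ be the determinant of this map. It is an invariant section of $q^* \det V_Y$ which has no zeros on $G$.

An \emph{arc} is a morphism $\gamma : \Spec R \to P$ which sends the generic point into $G$. It gives an element $g_\gamma := \varphi (\gamma)$ of $G (K)$ with entries in $R$. The matrices of $g_\gamma M$ have entries in $R$ as well, so
\[
\Lambda_\gamma := g_\gamma^{-1} (R^{\bd})
\]
is a lattice. Put $Z_\gamma := Z (\Lambda_\gamma)$. If a rational section of a line bundle on $P$ is regular and nowhere zero on $G$, then its order $\ord_\gamma$ along $\gamma$ is defined.

\begin{lemma} \label{lemma orders}
We have $\ord_\gamma \chi_\theta (\varphi) = \theta (Z_\gamma)$ and $\ord_\gamma b_Y = [Y, Z_\gamma]$.
\end{lemma}

\begin{proof}
The first formula holds because $Z_\gamma \simeq \Coker g_\gamma$. The $R$-module $\gamma^* q^* V_Y$ is saturated in the module of the graded linear maps $Y \to R^{\bd}$, and its generic fibre consists of the $A$-linear maps. So $g_\gamma$ identifies it with $\Hom_A (Y, \Lambda_\gamma)$. Consequently, $\ord_\gamma b_Y$ is the colength of $\Hom_A (Y, M_R)$ in $\Hom_A (Y, \Lambda_\gamma)$. This is $[Y, Z_\gamma]$ by~\eqref{equation split}.
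\end{proof}

Let $\eta$ be a bi-invariant volume form on $G$, viewed as a rational section of $\omega_P (\hE)$, and put
\[
\ell (\gamma) := - \ord_\gamma \eta.
\]
Since $\hE$ is $G$-stable, the action of $G$ defines a map $\alpha$ from the trivial bundle with fibre $\frg$ to the logarithmic tangent bundle $T_P (- \log \hE)$. This map is an isomorphism over $G$, and $\det \alpha$ is a non-zero multiple of $\eta^{-1}$. Hence $\ell (\gamma)$ is the length of the $R$-module $\Coker \gamma^* \alpha$.

A \emph{family of arcs} over a smooth irreducible affine variety $S$ is a morphism $\Spec k [S] [[t]] \to P$ under which the divisor of $\det \varphi$ and all $\hE_i$ pull back to multiples of the divisor $t = 0$. It gives an arc $\gamma_s$ for each $s \in S$. The condition on $\det \varphi$ ensures that $\lambda : s \mapsto \Lambda_{\gamma_s}$ is a morphism to a Grassmannian.

Differentiating the family in a direction $\xi \in T_s S$ gives a vector field $\partial_\xi \gamma$ along $\gamma_s$. A local equation $x$ of $\hE_i$ pulls back to a fixed power of $t$ times a unit, so $\partial_\xi x / x \in R$. Thus $\partial_\xi \gamma \in \gamma_s^* T_P (- \log \hE)$, and we get a linear map
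\[
\kappa_s : T_s S \to \Coker \gamma_s^* \alpha.
\]

\begin{lemma} \label{lemma tangent}
For general $s \in S$, the dimension of $\lambda (S)$ equals the rank of $\kappa_s$. In particular, $\dim \lambda (S) \leq \ell (\gamma_s)$.
\end{lemma}

\begin{proof}
Put $g := g_{\gamma_s}$. Over $K$ we have $\alpha^{-1} (\partial_\xi \gamma) = (\partial_\xi g) g^{-1}$. So $\kappa_s (\xi) = 0$ if and only if this matrix has entries in $R$. The first order deformation of $\Lambda_{\gamma_s}$ in the direction $\xi$ is
\[
g^{-1} \bigl( 1 - \varepsilon (\partial_\xi g) g^{-1} \bigr) R [\varepsilon]^{\bd},
\]
and it is constant under the same condition. Hence $\kappa_s$ and the differential of $\lambda$ have the same kernel. The claim follows from generic smoothness.
\end{proof}

For each $i$ choose an affine open subset $U_i \subseteq P$ which meets $\hE_i$, satisfies $U_i \setminus G = U_i \cap \hE_i$, and has \'etale coordinates $x_1, \ldots, x_n$ such that $x_1$ is an equation of $\hE_i$. If $E_i$ is not $\pi$-exceptional, we also require that $q (U_i)$ lies over an open subset of $X$ over which $\pi$ is an isomorphism.

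We call an arc \emph{transversal to $\hE_i$} if its closed point lies in $U_i$ and $\ord_\gamma x_1 = 1$. For such an arc, $\ord_\gamma$ coincides with the order along $\hE_i$. By Lemma~\ref{lemma orders} and~\eqref{equation hom}, the numbers
\[
\ell_i := \ell (\gamma), \qquad h_i := [Z_\gamma, M]
\]
and $\dim_k Z_\gamma$ are the same for all arcs transversal to $\hE_i$. Moreover, $Z_\gamma \neq 0$, since $\det \varphi$ vanishes on $\hE_i$.

\begin{lemma} \label{lemma transversal}
For every family of arcs transversal to $\hE_i$ we have $\dim \lambda (S) \leq \ell_i$, and equality holds for some such family.
\end{lemma}

\begin{proof}
The inequality is Lemma~\ref{lemma tangent}. Fix $m > \ell_i$. Let $S$ consist of the points $p \in U_i \cap \hE_i$ together with scalars $c_{j l}$, $1 \leq j \leq n$, $1 \leq l \leq m$, such that $c_{1 1} \neq 0$. The coordinates are \'etale, so the formulas
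\[
\gamma (0) = p, \qquad x_j (\gamma) = x_j (p) + \sum_l c_{j l} t^l
\]
define a family of arcs transversal to $\hE_i$. The bundle $T_P (- \log \hE)$ has the basis $x_1 \partial_1, \partial_2, \ldots, \partial_n$ on $U_i$. Therefore the fields $\partial_\xi \gamma$ span $\gamma_s^* T_P (- \log \hE)$ modulo $t^m$. As $t^m$ annihilates $\Coker \gamma_s^* \alpha$, the map $\kappa_s$ is surjective.
\end{proof}

\section{The canonical class} \label{section canonical}

We continue with the notation of Section~\ref{section arcs}. The algebra and the module are still arbitrary. Put
\[
a_i := h_i - \ell_i \qquad \text{and} \qquad B := \sum_i (1 - a_i) E_i.
\]

\begin{proposition} \label{proposition canonical}
We have $\omega_W (B) \simeq \det V_M \otimes (\det V_{\tau^- M})^{-1}$.
\end{proposition}

\begin{proof}
Let $L := \omega_W (E) \otimes (\det V_M)^{-1} \otimes \det V_{\tau^- M}$. By~\eqref{equation omegaP},
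\[
\widehat{\sigma} := \chi_{\theta_M} (\varphi) \, \eta \otimes b_{\tau^- M}
\]
is a rational section of $q^* L$. It is semi-invariant, and it is regular and nowhere zero on $G$.

We claim that $\widehat{\sigma}$ is constant along the fibres of $q : G \to \calO (M)$. By semi-invariance it is enough to consider the fibre $\Aut (M)$ over $M$. For $a \in \Aut (M)$, let $\delta (a)$ be the determinant of right multiplication by $a$ on $\End_A (M)$. Let $\delta' (a)$ be the determinant of left multiplication by $a$ on $\Hom_A (\tau^- M, M)$.

The automorphism $(w, \varphi) \mapsto (w, \varphi a)$ of $P$ preserves $\eta$, is the identity on $W$, and has determinant $\delta (a)$ on the fibres of $q$. Hence, on $\Aut (M)$ and up to constant factors, $\eta$ is the function $\delta^{-1}$, while $b_{\tau^- M}$ is the function $\delta'$. Taking the determinants of $a$ in~\eqref{equation AR} with $Z = M$, we get $\delta (a) = \chi_{\theta_M} (a) \delta' (a)$. This proves the claim.

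Thus $\widehat{\sigma} = q^* \sigma$ for a rational section $\sigma$ of $L$ without zeros and poles on $\calO (M)$. If $\gamma$ is transversal to $\hE_i$, then Lemma~\ref{lemma orders} and~\eqref{equation hom} give
\[
\ord_{E_i} \sigma = \ord_\gamma \widehat{\sigma} = \theta_M (Z_\gamma) - \ell_i + [\tau^- M, Z_\gamma] = a_i.
\]
So $\sum_i a_i E_i$ is a divisor of $L$, which is the assertion.
\end{proof}

\begin{proposition} \label{proposition lower}
If $A$ is tame, then $a_i \geq 0$ for all $i$. If $A$ is representation-finite, then $a_i \geq 1$ for all $i$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma transversal}, some family of arcs transversal to $\hE_i$ gives a set of lattices of dimension $\ell_i$. Apply Lemma~\ref{lemma tame} to this set.
\end{proof}

The next proposition says that $\pi_* B$ is always effective.

\begin{proposition} \label{proposition upper}
If $E_i$ is not $\pi$-exceptional, then $a_i \leq 1$.
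\end{proposition}

\begin{proof}
Let $\gamma$ be an arc transversal to $\hE_i$, put $Z := Z_\gamma$, and let $(\nu_0, u_0)$ be an admissible pair giving $\Lambda_\gamma$. Let $\Omega$ be a small open neighbourhood of $o := (\nu_0, u_0, 0)$ in $\End_A (Z) \times \Hom_A (Z, M) \times \bbA^1$.

First we construct a morphism $\Phi : \Omega \to U_i$. On $\Omega$ the modules~\eqref{equation coker} form a graded vector bundle. After trivializing it, we get a morphism $(N, \varphi) : \Omega \to \rep_A (\bd) \times \frg$. If $\det (c - \nu) \neq 0$, then $\varphi$ is invertible and $N \in \calO (M)$. Since $\Omega$ is smooth, the morphism lifts to $X \times \frg$.

Its restriction to the formal curve $(\nu_0, u_0, t)$ defines the lattice $\Lambda_\gamma$. Hence this restriction is the image of $g \gamma$ for some $g \in G (R)$. Changing the trivialization by a constant, we may assume that $g (0) = 1$. Then $o$ is sent to the image of $\gamma (0)$, near which $\pi$ is an isomorphism. After shrinking $\Omega$, we therefore obtain a lift to $W \times \frg$. It lands in the closed subset $P$, because a dense subset of $\Omega$ does. Shrinking once more gives $\Phi : \Omega \to U_i$.

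Put $f := x_1 \circ \Phi$. The arc $g \gamma$ is transversal to $\hE_i$, since $\hE_i$ is $G$-stable. So $f (o) = 0$ and $(\partial f / \partial c) (o) \neq 0$. Moreover, $f$ has the same zeros as $\det (c - \nu)$, because $U_i \setminus G = U_i \cap \hE_i$. It follows that near $o$ the function $\det (c - \nu)$ is a unit times a power of $f$.

Next we show that $Z$ is indecomposable. Put $m := \dim_k Z$. As $\nu_0$ is nilpotent, $\det (c - \nu)$ is a Weierstrass polynomial in $c$ at $o$. By the uniqueness in the Weierstrass preparation theorem, it equals $(c - \beta)^m$ for a power series $\beta$ in the other variables. Comparing coefficients gives $\beta = \tr \nu / m$, so
\[
\det (c - \nu) = (c - \tr \nu / m)^m \qquad \text{for all $\nu \in \End_A (Z)$}.
\]
Thus $\End_A (Z)$ has no non-trivial idempotents.

Finally, for the admissible pairs $(\nu, u)$ in a neighbourhood of $(\nu_0, u_0)$, the arcs $\Phi (\nu, u, t)$ form a family of arcs transversal to $\hE_i$. By Lemma~\ref{lemma family} with $p = 0$, their lattices form a set of dimension $h_i - 1$. Lemma~\ref{lemma transversal} now gives $h_i - 1 \leq \ell_i$.
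\end{proof}

\section{An obstruction to log canonicity} \label{section obstruction}

In this section the algebra $A$ is arbitrary.

\begin{proposition} \label{proposition obstruction}
Let $(Z_y)_{y \in S}$ be a $p$-parameter family such that each $Z_y$ is isomorphic both to a submodule and to a factor module of $M$. Let $\Delta$ be a boundary divisor on $X (M)$. If $(X (M), \Delta)$ is log canonical, then $p \leq 1$. If it is Kawamata log terminal, then $p = 0$.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{section arcs} and assume that $p \geq 1$. After shrinking $S$, the numbers $[Z_y, Z_y]$, $[Z_y, M]$ and $[M, Z_y]$ are constant, and no $Z_y$ is a direct summand of $M$.

Choose $m > 0$ such that $m (K_X + \Delta)$ is Cartier. The components of $\Delta$ are $G$-stable, so the corresponding invertible sheaf of rational $m$-canonical forms is $G$-linearized. The affine variety $X$ has a dense orbit, hence a unique closed orbit. The latter lies over the semisimple module, which is a fixed point, so it is a single point. By linear reductivity, the sheaf has a semi-invariant section $\omega$ which does not vanish at this point. The zero set of $\omega$ is closed and $G$-stable, so it is empty. Write $g^* \omega = \chi_\zeta (g) \omega$.

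Log canonicity means that $\omega$ is a regular section of $\omega_W (E)^{\otimes m}$. In the Kawamata log terminal case this section vanishes along every $E_i$. It has no zeros on $\calO (M)$, since $\Delta$ is a boundary divisor.

By~\eqref{equation omegaP}, $q^* \omega \otimes b_M^{-m}$ is a rational section of $\omega_P (\hE)^{\otimes m}$. It is semi-invariant with character $\chi_\zeta$, so it is a constant multiple of $\chi_\zeta (\varphi) \eta^m$. Lemma~\ref{lemma orders} yields, for every arc $\gamma$,
\begin{equation} \label{equation ell}
\ell (\gamma) = [M, Z_\gamma] + \frac{\zeta (Z_\gamma)}{m} - \frac{\ord_\gamma q^* \omega}{m}, \qquad \ord_\gamma q^* \omega \geq 0.
\end{equation}

If $u : Z_y \to M$ is injective, then $(0, u)$ is admissible. Let $T$ be the variety from Lemma~\ref{lemma family}. Trivializing the modules~\eqref{equation coker}, we get a rational map from $T \times \bbA^1$ to $P$. Its composition with the proper morphism $P \to \rep_A (\bd) \times \frg$ is defined at the generic point of the divisor $T \times \{ 0 \}$, so the map itself is defined there. Over a non-empty open subset of $T$ we thus obtain a family of arcs, whose lattices are those of the corresponding admissible pairs. Lemmas~\ref{lemma family} and~\ref{lemma tangent} and formula~\eqref{equation ell} give
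\begin{equation} \label{equation sub}
p - 1 + [Z_y, M] \leq [M, Z_y] + \zeta (Z_y) / m.
\end{equation}

In the Kawamata log terminal case this inequality is strict. For this it suffices to check that the closed points of our arcs lie in $\hE$. Otherwise $N (\nu, u, 0) \simeq M$, and we have an exact sequence
\[
0 \to Z_y \to Z_y \oplus M \to M \to 0.
\]
It splits, as one sees by applying $\Hom_A (M, -)$ and counting dimensions. Since $\nu$ lies in the radical of $\End_A (Z_y)$, the map $u$ is then a split monomorphism. This case was excluded.

Now apply the same argument to the module $D M$ over the opposite algebra and to its submodules $D Z_y$. Transposition identifies $X (D M)$ with $X$, and it intertwines the two actions through the automorphism $g \mapsto (g^{\mathrm{tr}})^{-1}$ of $G$. So we may use the same form $\omega$, whose character becomes $\chi_{- \zeta}$. We obtain
\begin{equation} \label{equation factor}
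p - 1 + [M, Z_y] \leq [Z_y, M] - \zeta (Z_y) / m.
\end{equation}
The sum of~\eqref{equation sub} and~\eqref{equation factor} is $2 (p - 1) \leq 0$. In the Kawamata log terminal case the inequality is strict, contrary to $p \geq 1$.
\end{proof}

\section{An example} \label{section example}

Let $A$ be the canonical algebra of type $(3, 3, 3)$. Its quiver has a source $\infty$, a sink $0$, and three arms $\infty \to (j, 2) \to (j, 1) \to 0$. The only relation is the sum of the three paths from $\infty$ to $0$. This algebra is tubular, hence tame~\cite[Chapter~5]{Rin}.

We write $(a; b, c; d)$ for the dimension vector with value $a$ at $0$, $b$ at each $(j, 1)$, $c$ at each $(j, 2)$, and $d$ at $\infty$. Put
\[
\bd' := (3; 2, 1; 0), \qquad \bd'' := (1; 1, 1; 1), \qquad \bh := \bd' + \bd'' = (4; 3, 2; 1).
\]
The vectors $\bd'$ and $\bd''$ lie in the radical of the Euler form, and $\langle \bd', \bd'' \rangle = 3 = - \langle \bd'', \bd' \rangle$. By~\cite[Chapter~5]{Rin}, the indivisible vector $\bh$ determines a sincere separating family of stable tubes of type $(3, 3, 3)$. The modules on the mouths of its homogeneous tubes have dimension vector $\bh$, and there are infinitely many of them. Let $M$ be one of these modules. Then $\tau M \simeq M$ and $[M, M] = 1$.

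\begin{proposition} \label{proposition example}
The variety $\ol{\calO (M)}$ is a normal complete intersection whose singularities are not rational.
\end{proposition}

\begin{proof}
We use three facts from~\cite{Bob}, applied to the above family of tubes.
\begin{itemize}
\item The variety $\ol{\calO (M)}$ is a normal complete intersection~\cite[Theorem~4]{Bob}. Indeed, $\calO (M)$ is maximal and the type is not $(2, 2, 2, 2)$.
\item Its ideal in $k [\rep_A (\bh)]$ is generated by the determinant $c^M$ of a square matrix whose kernel at a point $N$ is $\Hom_A (M, N)$~\cite[Sections~4 and~6]{Bob}.
\item Consider the modules $N' \oplus N''$, where $N'$ has dimension vector $\bd'$ and no summands to the right of the family, and $N''$ has dimension vector $\bd''$ and lies to the right of it. They form an irreducible constructible subset $C$ of $\rep_A (\bh)$ of codimension $- \langle \bd'', \bd' \rangle = 3$~\cite[Section~3]{Bob}.
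\end{itemize}

For $N = N' \oplus N'' \in C$ we have $[M, N] \geq \langle \bh, \bd'' \rangle = 3$, because $M$ has projective dimension $1$. Hence $c^M$ vanishes to order at least $3$ along $C$.

We can choose $N''$ with all arrows non-zero. Then the path from $\infty$ to $(1, 1)$ acts injectively on $N$. So the four equations of $\rep_A (\bh)$ have independent derivatives with respect to the entries of the arrow $(1, 1) \to 0$. Thus $\rep_A (\bh)$ is smooth at a general point of $C$.

Now cut by $\dim C$ general hyperplanes. From $\ol{\calO (M)}$ we obtain a surface which, at a point of $C$, is a hypersurface of multiplicity at least $3$ in a smooth threefold. Rational singularities pass to general hyperplane sections, and a rational hypersurface singularity of a surface has multiplicity at most $2$~\cite{Art}. The claim follows.
\end{proof}

\section{Proofs of the main results} \label{section proofs}

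\begin{proof}[Proof of Theorem~\ref{theorem tame}]
The duality $D$ exchanges the two hypotheses and preserves tameness, and $X (D M) \simeq X (M)$. So we may assume that $\tau^- M \simeq M' \oplus M''$, $M \simeq M' \oplus M_0$ and $[M'', M] = 0$. Then $V_{M''} = 0$, and Proposition~\ref{proposition canonical} gives
\[
\omega_W (B) \simeq \det V_{M_0}.
\]

Since $V_{M_0}$ is a subbundle of a trivial bundle, $(\det V_{M_0})^{-1}$ is generated by a finite dimensional space of sections. Let $H$ be the zero divisor of a general one. By Bertini's theorem, $H$ is smooth, contains no $E_i$, and $H + E$ has simple normal crossings. We have $K_W + B + H \sim 0$, so some rational volume form has divisor $- B - H$ on $W$.

Put $\Delta := \pi_* (B + H)$. This divisor is effective by Proposition~\ref{proposition upper}. The same form has divisor $- \Delta$ on $X$. Hence $K_X + \Delta \sim 0$ and
\[
\pi^* (K_X + \Delta) = K_W + B + H.
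\]
By Proposition~\ref{proposition lower}, all coefficients of $B + H$ are at most $1$. Thus $(X, \Delta)$ is log canonical.

If $\tau M \simeq M$, then $M$ has neither projective nor injective summands, and $\tau^- M \simeq M$. So we can take $M_0 = 0$ and $H = 0$. Then $\Delta = \pi_* B$ is a boundary divisor, and its coefficients are $0$ or $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem main}]
Condition (1) implies (3) by Proposition~\ref{proposition quoted}(1) and Theorem~\ref{theorem tame}. Clearly (3) implies (2).

Assume that $A$ is not tame, and let $F$ be the exact functor from Proposition~\ref{proposition quoted}(2). For $y = (1, y_2, y_3) \in k^3$, let $L_y$ be the $\Gamma$-module with basis $f_0$, $f_1$ and action
\[
x_i f_0 = y_i f_1, \qquad x_i f_1 = 0.
\]
These modules are indecomposable and pairwise non-isomorphic. After choosing bases over an open subset of the plane, the modules $F (L_y)$ form a $2$-parameter family.

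For $\beta = (1, 1, \beta_3)$ with $\beta_3 \neq 0$, let $J_\beta$ be the $\Gamma$-module with basis $e_0, \ldots, e_4$ in which the only non-zero products are
\[
x_i e_0 = e_i, \qquad x_i e_i = \beta_i e_4 \qquad (i = 1, 2, 3).
\]
It is cyclic over a local quotient of $\Gamma$, hence indecomposable. It is annihilated by $x_3^2 - \beta_3 x_1^2$ but not by $x_1^2$, so different $\beta$ give non-isomorphic modules.

Every $L_y$ is a factor module of $J_\beta$, via $e_0 \mapsto f_0$, $e_i \mapsto y_i f_1$ for $i = 1, 2, 3$, and $e_4 \mapsto 0$. It is also a submodule, via $f_0 \mapsto \sum_{i=1}^3 (y_i / \beta_i) e_i$ and $f_1 \mapsto e_4$. By exactness, every $F (L_y)$ is both a submodule and a factor module of $M_\beta := F (J_\beta)$. Proposition~\ref{proposition obstruction} shows that no boundary divisor makes $X (M_\beta)$ log canonical. The modules $M_\beta$ are indecomposable, pairwise non-isomorphic and of the same dimension, so (2) fails.
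\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary DB}]
By~\cite[Theorem~1.4]{KK}, it is enough to verify the hypothesis of Theorem~\ref{theorem tame}. In the first case it follows from Proposition~\ref{proposition quoted}(1). In the second case we take $M' = 0$.

A general module in a generically $\tau$-reduced component has the form $M = \bigoplus_j M_j$, where the $M_j$ are indecomposable, each $M_j$ is general in a generically $\tau$-reduced component $C_j$, and $[M_j, \tau M_l] = 0$ for $j \neq l$~\cite[Theorem~5.11]{CLS}. If $C_j$ has a dense orbit, then $[M_j, \tau M_j] = 0$. If it does not, then $\tau M_j \simeq M_j$ by Proposition~\ref{proposition quoted}(1). Let $M'$ be the sum of the $M_j$ of the second kind, and let $M''$ be the sum of the $\tau M_j$ of the first kind.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary selfinjective}]
Let $M := A^m$. Then $\tau^- M = 0$, and $V_M$ is a trivial bundle because $M$ is free. So in the proof of Theorem~\ref{theorem tame} we can take $H = 0$, and $\Delta = \pi_* B$ is a boundary divisor. If $A$ is tame, the resulting pair is log canonical. If $A$ is representation-finite, then $B \leq 0$ by Proposition~\ref{proposition lower}. Then $\Delta = 0$ and the pair is Kawamata log terminal.

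Conversely, every module of dimension at most $m$ is both a submodule and a factor module of $A^m$. If $A$ is not tame, it has a $2$-parameter family, as we saw above. If $A$ is tame and representation-infinite, then it has infinitely many indecomposable modules of some dimension, by the second Brauer--Thrall theorem~\cite{Bau}. Infinitely many of them are fibres of a single bimodule, and these fibres give a $1$-parameter family over an open subset of $\bbA^1$. In both cases Proposition~\ref{proposition obstruction}, applied to $A^m$ for large $m$, finishes the proof.
\end{proof}

\end{document}
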